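\documentclass[twoside,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\TT{\mathbb{T}}
\def\slto{\mathfrak{sl}(2|1)}
\def\LG{\mathrm{LG}}
\def\HLG{\mathrm{HLG}}
\def\HFK{\widehat{\mathrm{HFK}}}
\def\Sym{\operatorname{Sym}}
\def\wC{\widehat{C}}
\def\x{\mathbf{x}}
\def\y{\mathbf{y}}
\newcommand{\qn}[1]{{\left\{#1\right\}}}
\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{lem}[prop]{\bf Lemma}
\newtheorem{theo}{\bf Theorem}

\begin{document}
\title[Genus and fiberedness from $\slto$]{A Floer homology for the $\slto$ knot invariant that detects genus and fiberedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a categorification of the quantum $\slto$ invariant of knots, the Links--Gould polynomial, detects the Seifert genus and detects fibered knots. The homology is that of the double cover branched along two parallel copies of the knot, computed in the complement of the anti-diagonal. Its Alexander grading has maximum exactly twice the genus, and the top group has dimension one exactly when the knot is fibered.
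\end{abstract}
\maketitle

\section*{Introduction}

Geer and Patureau-Mirand \cite{GP} renormalized the vanishing quantum invariants of $\slto$ and showed that the result contains the Alexander polynomial. For a knot their invariant is, up to a fixed factor, the Links--Gould polynomial $\LG_K(t_0,t_1)$ of \cite{LG}. It is now known to share the three-dimensional properties of the Alexander polynomial. Its degree is a lower bound for the Seifert genus \cite{KoT,GL}, and its top coefficient is a monomial for fibered knots \cite{LV,ALV}. For the Alexander polynomial such one-sided statements become detection theorems after categorification \cite{OS3,Gh,Ni}. In this paper we prove both detection theorems for $\slto$.

We first need the homology. The determinant models of \cite{HK,CHKT} were proposed in part as preparation for such a theory; our route is different. Let $\FF=\ZZ/2$.

\begin{theo}\label{T:cat}
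There is a finite-dimensional $\FF$-vector space $\HLG(K)=\bigoplus\HLG_m(K;i,j)$, an invariant of the oriented knot $K\subset S^3$, such that
$$\sum_{m,i,j}(-1)^m\dim\HLG_m(K;i,j)\,t_0^it_1^j=\LG_K(t_0,t_1).$$
There is a spectral sequence from $\HLG(K)$ to $\HFK(K)\otimes\HFK(K)$, under which $i-j$ corresponds to the Alexander grading.
\end{theo}

Theorem \ref{T:cat} is proved in Sections \ref{S:inv} and \ref{S:Euler}. Write $\HLG(K,s)$ for the part with $i-j=s$, and $g(K)$ for the Seifert genus. Our main results are the following two theorems, proved in Sections \ref{S:genus} and \ref{S:fib}.

\begin{theo}\label{T:genus}
For every knot, $\max\{s:\HLG(K,s)\neq0\}=2g(K)$.
\end{theo}

\begin{theo}\label{T:fib}
A knot $K$ is fibered if and only if $\dim\HLG(K,2g(K))=1$.
\end{theo}

One half of each theorem follows from the spectral sequence and the corresponding theorem for $\HFK$. The other halves are upper bounds on $\HLG$, about which the spectral sequence says nothing. The usual proofs for $\HFK$ do not apply, because they use Heegaard moves that cross the anti-diagonal. We replace them by a cancellation argument on a disc-band surface and by a comparison of complexes under Hopf plumbing. The resulting statements categorify the theorems of \cite{KoT} and \cite{LV}.

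Several ingredients come from earlier work. The anti-diagonal filtration is due to Seidel and Smith \cite{SS}, following Manolescu \cite{Man}. Tweedy \cite{Tw} proved its invariance for links, and Section \ref{S:inv} adapts his argument; an annular version appears in \cite{HMR}. The relation between two-cables and $\HFK$ is used in \cite{GW}. The computation in Section \ref{S:Euler} follows the homological approach to $R$-matrices of \cite{FW}. Arcs and ovals as models for cups and caps appear in \cite{Bi,An} and in the program of Aganagic, LePage and Rap\v c\'ak \cite{ALR} for Lie superalgebras. The use of the Giroux--Goodman theorem in Section \ref{S:fib} follows \cite{LV}. We treat knots only; the multivariable invariant of links is not categorified here.

\section{Preliminaries}

\subsection{The quantum group}
Fix generic $\kappa,a\in\CC$ and put $q^x=e^{i\pi\kappa x}$ and $\qn x=q^x-q^{-x}$. Color a long knot by the four-dimensional module $V(0,a)$ of \cite{GP}. The Reshetikhin--Turaev functor gives a scalar. After the framing correction this is $\LG_K(t_0,t_1)$, with $t_0=q^{-2a}$ and $t_1=q^{2a+2}$. It equals $\qn a\qn{a+1}M(K)$ in the notation of \cite{GP}, and $\LG_K(t,t^{-1})=\Delta_K(t)^2$ \cite{Koh}.

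The quantum groups attached to different systems of simple roots are isomorphic as algebras, and their coproducts and $R$-matrices differ by a twist \cite{KT}. So they give the same knot invariants. As in \cite{GK}, we use two odd isotropic simple roots $\rho_1,\rho_2$ with $(\rho_1,\rho_2)=1$. For a weight $\mu$ put $\mu_k=(\mu,\rho_k)$, and let $h_k$ act on weight $\mu$ by $\mu_k$. The odd generators satisfy $E_k^2=F_k^2=0$ and $[E_k,F_l]=\delta_{kl}\qn{h_k}$, and
$$\Delta E_k=E_k\otimes1+q^{-h_k}\otimes E_k,\qquad \Delta F_k=F_k\otimes q^{h_k}+1\otimes F_k .$$
If $\mu_1+\mu_2=1$, the simple module $V_\mu$ with even highest weight vector $v$ is spanned by $v,F_1v,F_2v,F_1F_2v$, and
\begin{equation}\label{E:rel}
\qn{\mu_1}F_1F_2v=\qn{\mu_2}F_2F_1v .
\end{equation}
Its dual is $V_{\mu^*}$ with $\mu^*=(\mu_2,\mu_1)$, and $V(0,a)=V_\lambda$ with $\lambda=(-a,a+1)$. By the triangular form of the $R$-matrix, the braiding sends $v\otimes u$ to $q^{(\mu,\nu)}u\otimes v$ when $u$ has weight $\nu$.

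\subsection{The anti-diagonal}\label{SS:anti}
We use Heegaard Floer theory as in \cite{OS1,OS2}. Let $\pi:\Sigma\to\CC\cup\{\infty\}$ be a double cover of genus $N\geq2$, with involution $\iota$ and with two points $\infty_\pm$ over $\infty$. The \emph{anti-diagonal} $\nabla\subset\Sym^N\Sigma$ is the divisor of tuples containing a pair $\xi+\iota\xi$. A system $\alpha$ of $N$ attaching curves is \emph{separated} if the projections of its curves are pairwise disjoint. Then the torus $\TT_\alpha$ misses $\nabla$.

For a Whitney disc $\phi$ with boundary on separated tori, let $n_\pm(\phi)$ be its multiplicities at $\infty_\pm$, and put
$$\Theta_\pm(\phi)=\nabla\cdot\phi+n_\pm(\phi).$$
It is classical that $\nabla$ is the exceptional divisor of the Abel--Jacobi map, and that $\nabla+(\infty_\pm+\Sym^{N-1}\Sigma)$ is the pullback of a translate of the theta divisor (see \cite{Mac}). So $\Theta_\pm$ vanish on spheres.

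Let $(\Sigma,\alpha,\beta,\infty_+,\infty_-)$ be a diagram of a knot in $S^3$ with $\alpha$ and $\beta$ separated. Its generators have the Maslov grading $m$, taken with respect to $\infty_+$. They also have two relative gradings, defined for any $\phi\in\pi_2(\x,\y)$ by
$$i(\y)-i(\x)=\Theta_+(\phi),\qquad j(\y)-j(\x)=\Theta_-(\phi).$$
The difference $A=i-j$ is the relative Alexander grading.

Choose a generic path of almost complex structures which is the integrable one near $\nabla$. Then holomorphic polygons meet $\nabla$ nonnegatively. Let $C$ be the free $\FF[Q]$-module on the generators, with the differential of $\HFK$ in which each disc is weighted by $Q^{\nabla\cdot\phi}$. All continuation and polygon maps are weighted in the same way. Their usual identities persist, since $\nabla\cdot\phi$ is additive. Put $\wC=C/QC$. Its differential preserves $i$ and $j$. The $Q$-adic filtration gives a spectral sequence from $H(\wC)$ to the knot Floer homology of the diagram.

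Two generators $\x,\y$ with the same $A$ are joined by a unique domain $D(\x,\y)$ with $n_\pm=0$. For $Z\subset\Sigma$, let $\wC_Z$ be $\wC$ with $Z$ \emph{blocked}: only discs whose domain vanishes on $Z$ are counted. If $Z\subset Z'$, the total multiplicity on $Z'\setminus Z$ filters $\wC_Z$, with associated graded complex $\wC_{Z'}$. So in each Alexander grading
\begin{equation}\label{E:block}
\dim H(\wC_Z)\leq\dim H(\wC_{Z'}).
\end{equation}

\section{The complex of a knot}\label{S:inv}

A \emph{bridge diagram} consists of a finite set of punctures in $\CC$ and two families of arcs joining them, called \emph{lower} and \emph{upper}. The arcs of each family are disjoint. Together they form paths, each beginning with an upper arc at a \emph{leg} and ending with a lower arc at a \emph{head}. We push the arcs below and above the plane, and attach a downward ray to each leg and an upward ray to each head. A diagram with one path presents a long knot $K$. It has $d$ arcs of each kind and $2d+1$ punctures, which we call $z,w,z,\dots,z$ in order.

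A \emph{double} of this diagram replaces the path by two parallel copies. Each puncture $p$ becomes two points in a small disc $D_p$, inside which we allow any number of half twists. Let $\Sigma$ be branched at all these points, so that $N=2d$. Let $\alpha$ and $\beta$ be the preimages of the lower and the upper arcs. Both systems are separated.

\begin{lem}\label{L:sum}
This Heegaard diagram presents $K\#K^r$, where $K^r$ is the reverse of $K$.
\end{lem}
\begin{proof}
The diagram describes the double cover of a ball branched along two parallel copies of the long knot, with sutures the two lifts of the equator. A tube containing both copies is covered by a thickened annulus. Its complement is the exterior of $K$, which is covered trivially. So the cover consists of two copies of that exterior, glued along a meridional annulus and exchanged by the involution. The sutures are meridians.
\end{proof}

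We use three moves on bridge diagrams.
\begin{enumerate}
\item An isotopy of the plane, or of one family of arcs relative to the punctures.
\item A \emph{slide}: an arc is replaced by another with the same ends, the two bounding a disc that contains one other arc of the same family and no further puncture.
\item A \emph{stabilization}: a path is extended at its leg by a short lower arc and a short upper arc.
\end{enumerate}

\begin{lem}\label{L:moves}
Any two doubles of diagrams of $K$ are related by these moves.
\end{lem}
\begin{proof}
An \emph{insertion} reassigns a short piece of an arc, free of crossings, to the other family. The short arc can be moved along its path. It passes a crossing by a slide of the other strand over it. Next to a puncture it can be read as an insertion in either adjacent arc. At the leg it is a stabilization. So insertions are compositions of moves. Any two subdivisions of one underlying diagram have a common refinement by insertions.

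After insertions the paths end in short arcs. Drag these, in parallel pairs, to the unbounded region, sliding over them any arcs of the same family that they meet. This gives a subdivided two-cable of an ordinary long knot diagram. Two such cables differ by Reidemeister moves and by crossings next to the legs. After subdivision, Reidemeister moves I and II are isotopies. Move III is a slide over a short upper arc, and so is the removal of a crossing next to the legs.
\end{proof}

\begin{lem}\label{L:slide}
Let $\alpha,\alpha'$ be separated, with $\alpha'_l$ a small Hamiltonian translate of $\alpha_l$ for $l\geq2$. Suppose that $\alpha_1$ and $\alpha_1'$ meet in two points and cobound two regions missing $\infty_\pm$. Suppose that each region is either
\begin{itemize}
\item a bigon whose projection misses $\pi(\alpha_l)$ for $l\geq2$, or
\item a bigon with a hole bounded by $\alpha_2$, on whose interior $\pi$ is injective and misses $\pi(\alpha_l)$ for $l\geq3$.
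\end{itemize}
Then $C(\alpha,\beta)$ and $C(\alpha',\beta)$ are homotopy equivalent over $\FF[Q]$, preserving the relative gradings. The same holds with the roles of $\alpha$ and $\beta$ exchanged.
\end{lem}
\begin{proof}
The systems differ by isotopies and at most two handleslides, and their tori meet in $2^N$ points. Both regions represent discs missing $\nabla$. For a bigon one point moves. For a bigon with a hole two points move in the region, and they are never conjugate. Together with the thin bigons, these discs generate all classes with $n_+=0$ between the two tori. So all such classes have $\nabla\cdot\phi=0$.

Let $\alpha''$ be a small translate of $\alpha$. A triangle for $(\alpha'',\alpha',\alpha)$ with $n_+=0$ differs from a small triangle by such classes, so it also has $\nabla\cdot\psi=0$. By \cite[\S9]{OS1} the top generators $\theta,\theta',\theta''$ of the three pairs are cycles and $\theta'\theta=\theta''$. These identities therefore hold with no power of $Q$. The triangle map of $\theta''$ is the nearest point map plus terms of larger area, so it is an isomorphism. By associativity the map of $\theta$ has a left homotopy inverse, and that of $\theta'$ a right one. The same argument gives the map of $\theta'$ a left inverse, so both are equivalences. They are homogeneous because $\Theta_\pm$ vanish on all periodic classes.
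\end{proof}

The lemma covers isotopies through separated systems, taken in small steps. It also covers a handleslide across a pair of pants on whose interior $\pi$ is injective and misses the projections of the remaining curves.

\begin{prop}\label{P:inv}
The relatively graded homotopy type of $C$ depends only on $K$.
\end{prop}
\begin{proof}
Continuation maps give independence of the almost complex structure. A small motion of the branch points does not change compact regular moduli spaces. With Lemma \ref{L:slide}, this handles isotopies.

In a slide, the lifts of the old and new arcs meet at two branch points. The disc between the arcs, cut along the enclosed arc, lifts to two bigons with a hole, each projecting injectively. So Lemma \ref{L:slide} applies.

In a stabilization at a leg $s$, a small disc around $s$ and the two new points lifts to a one-holed torus. The two new curves meet once in it. The only other curve that enters it is the lift $\beta_1$ of the upper arc at $s$. Together with the new $\beta$-curve, $\beta_1$ cuts the torus into two annuli exchanged by $\iota$. By Lemma \ref{L:slide} we may slide $\beta_1$ off the torus across one of them. We get a standard stabilization, at the branch point $s$, of a diagram isotopic to the old one.

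Stretch the connected sum neck $\iota$-equivariantly, starting from a path of almost complex structures that is also integrable near $s+\Sym^{N-1}\Sigma$. The spliced path of \cite[\S10.2]{OS1} is then integrable near the anti-diagonal. The gluing theorem there identifies the moduli spaces of index one in corresponding classes $\phi$ and $\phi'$. The class $\phi'$ is made by the same local modification at each point where $\phi$ covers $s$. So $\nabla\cdot\phi'-\nabla\cdot\phi$ is a constant times the multiplicity at $s$. The constant is zero, since the sphere of multiplicity one has intersection $-1$ with $\nabla$ in every genus.
\end{proof}

We define $\HLG(K)=H(\wC)$. All the equivalences above remain valid with a set $Z$ blocked, provided that the regions used miss $Z$. The involution $\iota$ preserves both tori of a double and exchanges $\infty_\pm$. Hence the homology is symmetric in the Alexander grading.

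\section{Proof of Theorem \ref{T:cat}}\label{S:Euler}

\subsection{Ovals}
Join the two branch points in each $D_p$ by a slit. The complement of the slits lifts to two \emph{sheets} $\Sigma^\pm\ni\infty_\pm$. They are joined by the \emph{necks} $\pi^{-1}(D_p)$.

A disc neighborhood of a doubled arc lifts to a two-holed torus. The two curves over the doubled arc cut it into two pairs of pants, exchanged by $\iota$. By Lemma \ref{L:slide} we may replace either curve by either boundary circle. For each lower arc we keep one curve $\tilde a$ and take the \emph{oval} $O\subset\Sigma^+$. For each upper arc we keep one curve $\tilde b$ and take the oval $O'\subset\Sigma^-$.

The $d$ ovals $O$ meet only the $d$ curves $\tilde b$. So every generator consists of $d$ \emph{red} points $x_k\in O\cap\tilde b\subset\Sigma^+$ and $d$ \emph{blue} points $y_l\in\tilde a\cap O'\subset\Sigma^-$. Let $X\subset\Sym^{2d}\Sigma\setminus\nabla$ be the configuration space of $d$ red and $d$ blue points in $\CC\setminus\bigcup D_p$, placed in the two sheets. On $X$ define
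$$W_+=\frac{\prod(x_k-y_l)}{\prod(x_k-z)\prod(y_l-w)},\qquad W_-=\frac{\prod(x_k-y_l)}{\prod(x_k-w)\prod(y_l-z)},$$
where the products run over all points and all punctures of the indicated type.

\begin{lem}\label{L:wind}
Any two generators are joined by a disc $\phi$ with $\partial\phi\subset X$. For such a disc, $\Theta_\pm(\phi)$ is the winding number of $W_\pm$ along $\partial\phi$.
\end{lem}
\begin{proof}
The classes $\nu_p$ of the necks span an isotropic lattice $\Lambda\subset H_1(\Sigma)$, with the single relation $\sum\nu_p=0$. The ovals represent the sums $\pm(\nu_z+\nu_w)$ for consecutive punctures. These generate $\Lambda$, since the number of punctures is odd. Join the generators by paths in $\TT_\alpha\cap X$ and $\TT_\beta\cap X$, and add ovals to make the loop null-homologous in $\Sigma$. It then bounds a Whitney disc.

The kernel of $H_1(X)\to\Lambda$ is generated by four kinds of loops. Each bounds a standard disc, on which $(\Theta_+,\Theta_-)$ is as follows.
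\begin{itemize}
\item Two points of one color are exchanged. The value is $(0,0)$.
\item A red point circles a blue point. The value is $(1,1)$.
\item A red point runs clockwise around everything. The disc covers $\infty_+$, and the value is $(1,0)$.
\item A red and a blue point rotate together around a neck. In a coordinate $\zeta$ on the neck with $\iota\zeta=1/\zeta$, the loop contracts within $\zeta_1\zeta_2=\text{const}\neq1$. The value is $(0,0)$.
\end{itemize}
In each case these are the winding numbers of $W_+$ and $W_-$. So $\partial\phi$ bounds a chain, made of standard discs and a chain in $X$, for which the formula holds. Its difference with $\phi$ is a cycle whose image in the Jacobian lifts to the cover with fundamental group $\Lambda$. The theta class vanishes on that cover, since $\Lambda$ is isotropic.
\end{proof}

Give red and blue points the weights $-\rho_1$ and $-\rho_2$, and the punctures $z$ and $w$ the weights $\lambda$ and $\lambda^*$. Let $\Psi=\prod(u'-u)^{\kappa(\mu,\mu')}$, where the product is over pairs of points or punctures $u,u'$, of weights $\mu,\mu'$. On $X$ we have $\Psi=\text{const}\cdot W_+^{-\kappa a}W_-^{\kappa(a+1)}$. Let $\chi$ be the graded Euler characteristic of $\wC$. By Lemma \ref{L:wind}, $\chi$ is, up to a unit, the intersection number of $\TT_\alpha\cap X$ with $\TT_\beta\cap X$, where each point is weighted by the ratio of the branches of $\Psi$ on the two cycles.

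\subsection{The braiding}
From now on shrink the discs $D_p$ to points. Consider a rectangle with weighted punctures on the real axis. Let $H$ be the sum, over all numbers of red and blue points, of the middle-dimensional homology of the configuration space with coefficients in $\Psi$, relative to the configurations that touch the top side. Call a branch \emph{principal} if each factor has its principal value when $u'$ lies to the right of $u$. Placing rectangles side by side, with principal branches for the new factors, gives a product $\xi\otimes\xi'$.

Let $F_k$ add a point of color $k$ that runs along the right, bottom and left sides. It comes first in the orientation, and its branch is principal on the right side. Push this path up to the top between two rectangles. Passing beneath a point of weight $\mu$ multiplies the branch by $q^{\mu_k}$, so
$$F_k(\xi\otimes\xi')=F_k\xi\otimes q^{h_k}\xi'+(-1)^{|\xi|}\xi\otimes F_k\xi' .$$
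Let $T_\mu$ be the free module over the free algebra $\CC\langle F_1,F_2\rangle$ on a vector $v$ of weight $\mu$. It maps onto $V_\mu$. Sending $v$ to the empty configuration gives maps from tensor products of the $T_\mu$ to $H$, and these commute with the $F_k$.

The module $T_\mu\otimes T_\nu$ is freely generated by $v\otimes T_\nu$, and also by $T_\mu\otimes v$. So there is a unique isomorphism $T_\mu\otimes T_\nu\to T_\nu\otimes T_\mu$ which commutes with the $F_k$ and sends $v\otimes u$ to $q^{(\mu,\operatorname{wt}u)}u\otimes v$. It covers the braiding of $V_\mu\otimes V_\nu$, which has the same two properties. The counterclockwise half twist on $H$ has them too. It commutes with the $F_k$ because it fixes the boundary, and it carries the chain $u$ rigidly over the left puncture. Thus braids act on our classes through the $R$-matrix.

\subsection{Cups and caps}
Take adjacent punctures of weights $\mu$ and $\mu^*$. The \emph{cap} is the product of the red open segment between them and a blue oval around them. Intersection with it is a functional $\varepsilon$ on $T_\mu\otimes T_{\mu^*}$. It kills the images of $F_1$ and $F_2$, so it is determined by its values on $F_2F_1v\otimes v$ and $F_1F_2v\otimes v$. In both, the red path meets the segment once, and the blue path meets the upper side of the oval twice. On the cap take the branch that is principal when the blue point is to the right of the red one. Up to a common sign,
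\begin{align*}
\varepsilon(F_2F_1v\otimes v)&=1-q^{-2\mu_1}=q^{-\mu_1}\qn{\mu_1},\\
\varepsilon(F_1F_2v\otimes v)&=-q^{-1}(1-q^{2\mu_2})=q^{-\mu_1}\qn{\mu_2}.
\end{align*}
These values respect \eqref{E:rel}. The evaluation on $V_\mu\otimes V_{\mu^*}$ also kills the images of the $F_k$ and respects \eqref{E:rel}. So $\varepsilon$ is a nonzero multiple of it.

The \emph{cup} is the product of a red oval and the blue segment. Regularize the segment by small circles around its ends; this creates no intersection with blue ovals. Let $\gamma,\gamma'$ be the blue rays from the top side to the two punctures, with the branch of the segment. Then $F_2v\otimes v=(1-q^{2\mu_2})\gamma$ and $v\otimes F_2v=q^{-\mu_1}(1-q^{2\mu_1})\gamma'$. So the segment $\gamma'-\gamma$ is
$$u=\frac{q^{-\mu_2}}{\qn{\mu_2}}\,F_2v\otimes v-\frac1{\qn{\mu_1}}\,v\otimes F_2v ,$$
and the cup is $F_1u$. In $V_\mu\otimes V_{\mu^*}$ the vector $u$ spans the kernel of $E_2$ in its weight space. This tensor product is free over $\CC[F_1]/F_1^2$, because $V_\mu$ is. So its invariant vector has the form $F_1u'$. Applying $E_2$ gives $E_2u'=0$. Hence the cup is a nonzero multiple of the coevaluation.

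\begin{proof}[Proof of Theorem \ref{T:cat}]
After an isotopy the punctures alternate $z,w,\dots,z$ along the real axis, and the upper arcs join the punctures $2k-1$ and $2k$. The lower arcs are then the images, under a braid, of the segments joining $2k$ and $2k+1$. By the above, the weighted intersection number is the Reshetikhin--Turaev scalar of the long knot times a constant independent of the braid. For the trivial braid there is one generator, so this constant is $\pm$ a power of $q$.

Thus the rational function $\chi/\LG_K$ of $t_0,t_1$ is entire and nowhere zero as a function of $(\kappa,a)$. It is therefore a monomial times a constant. Both polynomials equal $1$ at $t_0=t_1=1$, so the constant is $1$. We fix the absolute gradings $i,j$ by requiring $\chi=\LG_K$. Then $A=i-j$ is the symmetric Alexander grading, since $\LG_K(t,t^{-1})$ is symmetric. Invariance is Proposition \ref{P:inv}. The spectral sequence comes from \S\ref{SS:anti}, Lemma \ref{L:sum} and the K\"unneth formula \cite{OS2}.
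\end{proof}

\section{The Seifert genus}\label{S:genus}

\subsection{Flat diagrams}
Let $G$ be a Seifert surface of genus $g\geq1$ for $K$. View it as a \emph{base} disc with $2g$ bands. Since $G$ is orientable, we may assume that its projection is an immersion, with double points only where bands cross. Open $K$ at a \emph{gap} in the boundary of the base, facing the unbounded region. Then the interior of the base is joined to $\infty$ through the gap.

Divide each band by transverse \emph{cuts}, the first and last at its feet, into at least three rectangles. These are alternately lower and upper, beginning and ending with lower ones. Arrange that at each crossing an upper rectangle passes over a lower one. The edges of the rectangles are the arcs of a bridge diagram. The boundary arcs of the base are upper, except for a short lower arc ending at the head. We also allow short lower arcs to be \emph{inserted} in them. We add three kinds of cuts in the base: one joining the ends of each inserted arc, one from the start of the last lower arc to the leg, and one from the head through the gap to $\infty$. Now exactly one cut leaves each puncture, on the side of $G$. We call this a \emph{flat diagram}, and the side of $G$ the \emph{inner} side.

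Double the diagram without twists, and let the cuts end at the inner branch points. Pass to ovals, keeping the inner curve $\tilde a$ for each lower arc and the outer curve $\tilde b$ for each upper arc. For each upper rectangle, replace one of its two ovals $O'$ by an oval $\bar O\subset\Sigma^-$ around the whole rectangle. Lemma \ref{L:slide} allows this. For some inserted arcs we will keep both original curves instead of using an oval. Everything in this section holds in that case as well.

The lifts of the cuts form a $1$-chain joining $\infty_+$ and $\infty_-$. Coorient it so that a crossing from the upper to the lower side counts $-1$ in $\Sigma^+$ and $+1$ in $\Sigma^-$. Counting crossings gives a \emph{height} function on each curve. It is $-1$ on the inner sides of the ovals $O$ and $O'$ and on the halves of the curves $\tilde a$ in $\Sigma^+$. It is $0$ elsewhere. The \emph{degree} of an intersection point is its $\alpha$-height minus its $\beta$-height. Let $\deg\x$ be the sum of the degrees of the points of $\x$.

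\begin{lem}\label{L:deg}
We have $A=\deg$ or $A=-\deg$.
\end{lem}
\begin{proof}
For any disc, $n_--n_+$ is, up to sign, the intersection number of the boundary of its domain with the chain. So the statement holds up to an additive constant. The Euler characteristic for $A$ is symmetric and nonzero. It therefore suffices to show that the one for $\deg$ is symmetric.

The latter is the determinant of the intersection matrix of the curves, with each point weighted by $\pm t^{\deg}$. Introducing the ovals $\bar O$, or keeping both curves of an inserted arc, changes this matrix by row and column operations. So we may use one oval for every arc. The determinant is then the product of a red and a blue determinant. Suppose a lower and an upper arc meet with height difference $h$, measured in $\Sigma^+$; in a flat diagram $h=0$. A crossing contributes $\pm t^h(1-t^{-1})$ to the red matrix and $\pm t^{-h}(1-t)$ to the blue one, with the same sign. A common endpoint contributes $\pm t^h$ and $\pm t^{-h}$, again with the same sign. So the two matrices are exchanged by $t\mapsto t^{-1}$.
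\end{proof}

\subsection{Survivors}
Each lower rectangle has a \emph{strip} in $\Sigma^-$ between its two curves $\tilde a$. It runs from the first to the last $\beta$-segment that crosses from one curve to the other. We call these segments \emph{rungs}. Different strips are disjoint.

Suppose that the points of $\x$ on both curves lie on rungs. Exchanging the two rungs gives another generator, joined to $\x$ in one direction by an embedded rectangle. This rectangle has a unique holomorphic representative. It misses $\nabla$ unless a point of $\x$ in $\Sigma^+$ projects into it, and such a point lies on the inner side of an oval $O$. Call $\x$ a \emph{survivor} if it has no such exchange missing $\nabla$.

Block the complement of the strips. A nonnegative domain in a strip has as its boundary on each $\tilde a$ a single arc, so it is one of these rectangles. Exchanges in different strips are independent. Hence the blocked complex is a sum of tensor products of acyclic two-term complexes, together with one copy of $\FF$ for each survivor. By \eqref{E:block} we obtain the following.

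\begin{lem}\label{L:surv}
If $Z$ misses the strips, a summand of $\wC_Z$ spanned by generators, none of which is a survivor, is acyclic.
\end{lem}

In a survivor, every lower rectangle has at least one of the following.
\begin{enumerate}
\item[(a)] A point where one of its curves $\tilde a$ meets an oval of the base.
\item[(b)] A point where one of its curves $\tilde a$ meets the oval $O'$ of an adjacent upper rectangle, at their common puncture. This point has $\beta$-height $0$.
\item[(c)] A point of height $-1$ on one of its $\alpha$-curves.
\end{enumerate}
Call the points in (b) and (c) \emph{defects}.

\begin{lem}\label{L:top}
Every survivor has $\deg\leq2g$. If equality holds, then:
\begin{enumerate}
\item each lower rectangle at a foot has one point of type {\rm(a)} and no defect;
\item every other lower rectangle has exactly one defect;
\item the points on the ovals of the base do not depend on the survivor, and they lie on curves $\tilde a$.
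\end{enumerate}
\end{lem}
\begin{proof}
Let $n_U$ and $n_L$ be the numbers of upper and lower rectangles, so that $n_L=n_U+2g$. The inner sides of the base ovals meet no $\alpha$-curve. So the only positive contributions to $\deg$ are at most $1$ from the oval $O'$ of each upper rectangle. Each defect lowers the resulting bound $n_U$ by one. Only the $4g$ lower rectangles at the feet can have a point of type (a). Hence
$$\deg\leq n_U-(n_L-4g)=2g .$$
In case of equality, each foot uses a base oval. So does the curve $\tilde a$ of each inserted arc and of the last lower arc, as these meet no other $\beta$-curve. This accounts for all base ovals. The first one meets no lower arc at the leg, so it is used at its final puncture. The same then holds for each of the others in turn.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:genus}]
The unknot has a diagram with one generator. Otherwise take $G$ of minimal genus $g$. Lemmas \ref{L:deg}--\ref{L:top} and the symmetry in $A$ give $\HLG(K,s)=0$ for $|s|>2g$. By Theorem \ref{T:cat},
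\begin{equation}\label{E:lower}
\dim\HLG(K,2g)\geq\big(\dim\HFK(K,g)\big)^2,
\end{equation}
and the right side is positive by \cite{OS3}.
\end{proof}

\section{Hopf plumbing and fiberedness}\label{S:fib}

For a Seifert surface $G$ of genus $g\geq1$ with connected boundary, put $r(G)=\dim\HLG(\partial G,2g)$. A \emph{top survivor} is a survivor of the largest degree allowed by our bound. A \emph{mark} is a point of $\Sigma$ over a point between the two parallel copies of a lower arc. In an oval diagram we use the mark in $\Sigma^+$. It lies inside the oval $O$, and outside the pair of pants used to create $O$. The next lemma says that certain marks are invisible in the extreme gradings.

\begin{lem}\label{L:mark}
In the double of a flat diagram, blocking any set of marks on inserted arcs does not change the dimension of the homology in the gradings $A=\pm2g$.
\end{lem}
\begin{proof}
By \eqref{E:block} it suffices to block both marks $\xi^\pm$ on each of the arcs concerned. By the symmetry $\iota$ it then suffices to treat $\deg=2g$. Keep both curves for these arcs, and use ovals elsewhere.

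By Lemma \ref{L:top}, two top survivors $\x,\y$ have the same point on the inner curve $\tilde a$ of such an arc. So $\tilde a$ occurs in $\partial D(\x,\y)$ with a constant coefficient. In each sheet, $\tilde a$ separates the region of $\xi^\pm$ from the region of $\infty_\pm$. Moreover $\xi^+$ and $\xi^-$ lie on opposite sides of $\tilde a$, because $\iota$ reverses $\tilde a$ and preserves the orientation of $\Sigma$. Hence the multiplicities of $D(\x,\y)$ at $\xi^+$ and $\xi^-$ add up to zero.

So all top survivors have the same level in the filtration by total multiplicity at the marks. By Lemma \ref{L:surv}, the homology of the associated graded complex is concentrated in that level. The spectral sequence therefore collapses.
\end{proof}

For a properly embedded arc $c\subset G$, let $G+c$ denote the result of plumbing a Hopf band, of either sign, along $c$. For disjoint arcs, the boundary components after plumbing correspond to those of the surface cut along the arcs.

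\begin{prop}\label{P:plumb}
Let $c,c'$ be disjoint arcs in $G$. If $G$ and $G'=G+c+c'$ both have connected boundary, then $r(G')=r(G)$.
\end{prop}
\begin{proof}
\emph{Step 1: the two diagrams.} The surface cut along $c\cup c'$ is connected. So we can choose a flat diagram of $G$ in which $c$ and $c'$ are the cocores of the bands at the two feet next to the gap. Let each of these bands begin, at that foot, with five rectangles $L_1,U_1,L_2,U_2,L_3$ free of crossings. Call this a \emph{stretch}. Its \emph{top} edge is the one nearer to the gap along $K$, and we arrange that it faces the unbounded region. Insert a lower arc in the base arc adjacent to the bottom edge of each $L_1$. Let $Z_0$ consist of the marks on these two arcs. Let $Z_0'$ consist of the marks on the top edges of the two rectangles $L_3$.

Plumbing replaces the two edges of $U_1$ by a clasp. Name the corners of $U_1$ so that its edges are $ps$ and $p's'$, with $p,s'$ on the cut next to $L_2$. The sign of the Hopf band determines which of these two corners is $p$. The clasp consists of two upper arcs $\delta,\delta'$. The arc $\delta$ starts at $p'$, runs through $U_1$ and crosses the cut $ps'$. It then turns around $p$, passing over the lower arc at $p$, and follows the outer side of the edge $ps$ to $s$. The arc $\delta'$ is its image under the half-turn of $U_1$.

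This gives a diagram of $\partial G'$ with the same $\Sigma$ and the same $\alpha$. We keep the oval $\bar O$ around $U_1$ and the clasp. As the other oval $O'$ we take that of $ps$ in the old diagram and that of $\delta$ in the new one. We allow any twisting of the new upper arcs inside the necks of the stretches; it does not affect the generators.

\emph{Step 2: top survivors.} In the new diagram the height of $\delta$ in $\Sigma^+$ drops by one at the cut. It meets four red points: on the oval at $p'$, on the inner and outer sides of the oval at $p$, and on the oval at $s$. Their degrees are $0,0,1,1$. The same holds for $\delta'$. Isotope the old edge $ps$ so that it agrees with $\delta$ between the last two points, and similarly for $p's'$. We call these portions the \emph{common parts}.

The oval of $\delta$ has a point of degree $0$ at $p'$, points of degrees $0$ and $-1$ on the lower arc at $p$, and a point of degree $-1$ at $s$. Arrange that the old oval $O'$ passes through the point $y_0$ of degree $0$ on the lower arc at $p$. The column of $\bar O$ in the intersection matrix is $t$ times a signed sum of the columns of the ovals of $\delta$ and $\delta'$. So the proof of Lemma \ref{L:deg} gives $\pm A=\deg-2$ in the new diagram.

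Any point on the oval of $\delta$ is a defect of type (b), and $\delta,\delta'$ add at most $2$ to the degree at each clasp. So the proof of Lemma \ref{L:top} gives $\deg\leq2g+4$ for survivors, with the same equality conditions. This is the degree that computes $r(G')$.

In both diagrams, the blue points of a top survivor along a stretch are now forced. The rectangle $L_1$ uses a base oval and the oval $\bar O$ of $U_1$. The oval $O'$ of $U_1$ must then be the defect of $L_2$, at $y_0$. The other point of $L_2$ lies on the oval $\bar O$ of $U_2$, and so on through $L_3$. In the new diagram, the red points on $\delta$ and $\delta'$ lie on the common parts.

\emph{Step 3: domains.} Let $Z\subset\Sigma$ be the union of the following: the region of $\infty_+$ in the old diagram; the necks of the stretches; the insides in $\Sigma^+$ of the ovals $O$ of $L_1$ and $L_2$; the insides in $\Sigma^-$ of the ovals $\bar O$ of $U_1$; and $Z_0\cup Z_0'$. The two diagrams coincide outside $Z$, and $Z$ misses the strips.

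Let $\x,\y$ be top survivors in either diagram, and $D=D(\x,\y)$. By Lemma \ref{L:wind}, $\partial D$ enters no neck. By Step 2, along a stretch it consists in $\Sigma^-$ of whole ovals. In $\Sigma^+$ it uses $\delta,\delta'$ only along the common parts. Hence $D$ vanishes on the old region of $\infty_+$. Also, $D$ has equal multiplicities at the two necks of any one arc of a stretch, of any base arc, and of any inserted or final lower arc. On the rest of $Z$ its values are among these neck multiplicities.

The multiplicity is zero at the leg and at the head, since these necks adjoin $\infty_+$ and $\infty_-$ respectively. So it is zero along the top edge of $L_1$. In the old diagram it is then zero along the whole top edge, and along the bottom edge it equals the value at $Z_0$. In the new diagram the clasp joins the two edges of $L_1$ to each other, and likewise those of $L_2$. So the multiplicity is zero along $L_1$, and along both edges beyond the clasp it equals the value at $Z_0'$.

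Thus $D$ vanishes on $Z$ as soon as it vanishes on $Z_0$ (old diagram) or on $Z_0'$ (new diagram). The complex with these marks blocked splits according to the multiplicities at the marks. In each summand, the top survivors lie in one level of the filtration defined by $Z$. By Lemma \ref{L:surv}, blocking all of $Z$ does not change its homology in the top degree.

With $Z$ blocked, the generators of top degree that contain both points $y_0$, and whose points on the upper arcs of the two $U_1$ lie on the common parts, span a summand. Indeed, the points $y_0$ and the other red points on these arcs are surrounded by $Z$. This summand contains all top survivors. It is the same complex for both diagrams, since they agree near its generators and near the domains that are counted. So in the top degree, the old diagram with $Z_0$ blocked and the new diagram with $Z'_0$ blocked have homology of the same dimension. By Lemma \ref{L:mark}, the first dimension is $r(G)$.

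\emph{Step 4: a flat diagram for $G'$.} The cocore of each Hopf band is the arc joining the two strands of the clasp on its top side. Slide its ends along $\partial G'$ to the gap and to the top edge of $L_3$. We obtain two arcs of $G'$ that lie in the unbounded region. After an isotopy of $G'$, their neighborhood in $G'$ is a flat disc, lying on the other side of the knot from the base of $G$. Enlarge this disc to a base for $G'$ and isotope the bands to a flat position. This gives a flat diagram of $G'$ in which the marks $Z_0'$ lie on inserted arcs.

The two diagrams of $\partial G'$ agree near the two arcs and are isotopic away from them. By the freedom of twisting in Step 1, we may assume the same for their doubles. They are then related by Reidemeister moves away from the marks, and by insertions. Moving an insertion along a path does not cross a mark. So the blocked homologies agree, and by Lemma \ref{L:mark} the second dimension in Step 3 is $r(G')$.
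\end{proof}

Hopf plumbing changes the number of boundary components, and $r$ is defined only for knots. The next lemma removes this difficulty.

\begin{lem}\label{L:ext}
The function $r$ extends to all fiber surfaces of positive genus so that $r(G+e)=r(G)$ for every arc $e$.
\end{lem}
\begin{proof}
Let $G$ have $\ell\geq2$ boundary components. Call an arc \emph{joining} if its ends lie on different components. Define $r(G)=r(G+c)$ for a joining arc $c$, by induction on $\ell$. We must show that this is independent of $c$ and of the sign. Any two joining arcs are connected by a chain of joining arcs in which consecutive ones are disjoint: surger one along the other at its first intersection. So let $c,c'$ be disjoint, with arbitrary signs.

Suppose $\ell\geq3$. If $c$ and $c'$ join different pairs of components, both values equal $r(G+c+c')$. Otherwise compare both with a disjoint joining arc that starts on a third component.

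Suppose $\ell=2$. If $c\cup c'$ does not separate $G$, choose a disjoint arc $c''$ such that $G+c+c'+c''$ has connected boundary. Proposition \ref{P:plumb} gives $r(G+c)=r(G+c+c'+c'')=r(G+c')$. If $c\cup c'$ separates $G$, one side has positive genus. Compare both arcs with a joining arc in that side which does not separate it.

Now let $e$ be nonseparating, with both ends on one component. If $\ell=1$, choose a disjoint arc $c$ that is joining in $G+e$. Then $r(G+e)=r(G+e+c)=r(G)$ by Proposition \ref{P:plumb}. If $\ell\geq2$, choose a joining arc $c$ of $G$ disjoint from $e$. By induction $r(G+e)=r(G+c+e)=r(G+c)=r(G)$.

Finally let $e$ be separating. Choose a nonseparating arc $c$ with one end on each side of $e$. Plumb along $e$ from above and along $c$ from below; the side does not affect the isotopy class of a Hopf stabilization. The arc $c$ is nonseparating in $G+e$, and $e$ is nonseparating in $G+c$. So again $r(G+e)=r(G+e+c)=r(G+c)=r(G)$.
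\end{proof}

\begin{proof}[Proof of Theorem \ref{T:fib}]
The unknot is clear. If the top group has dimension one, then so does $\HFK(K,g(K))$ by \eqref{E:lower} and \cite{OS3}. So $K$ is fibered by \cite{Gh,Ni,Ju}.

Conversely, let $G$ be the fiber of a nontrivial fibered knot. Giroux and Goodman \cite{GG} proved that any two fiber surfaces in $S^3$ become isotopic after plumbing suitable Hopf bands to each. Apply this to $G$ and the fiber of the trefoil. By Lemma \ref{L:ext} the two have the same value of $r$. For the trefoil this value is $1$, as we check next.
\end{proof}

\section{Some examples}

A two-bridge knot of determinant $n$ has a diagram with $d=1$ whose two arcs cross $(n-1)/2$ times. There are $n$ red and $n$ blue points, hence $n^2$ generators. Since $\dim\HFK(K)=n$, the differential vanishes and the spectral sequence collapses. In particular, the top group of the trefoil has dimension one.

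For the right-handed trefoil, Lemma \ref{L:wind} gives the following gradings $(i,j)$ and signs. The rows are the red points and the columns are the blue points.
$$\begin{array}{ccc}
+(0,0)&+(0,-2)&-(0,-1)\\
+(-2,0)&+(-1,-1)&-(-2,-1)\\
-(-1,0)&-(-1,-2)&+(-1,-1)
\end{array}$$
Inverting the variables gives the polynomial of the mirror image,
$$1+2t_0t_1-(1+t_0t_1)(t_0+t_1)+t_0^2+t_1^2 .$$
This is the value of $\LG_{3_1}$ recorded in \cite{GP}, with $t_0=qp^{-2}$ and $t_1=qp^2$.

The Conway and Kinoshita--Terasaka knots are mutants, so they have the same Links--Gould polynomial \cite{DKL}. Their genera are $3$ and $2$ \cite{Ga}. By Theorem \ref{T:genus}, $\HLG(K,6)$ is nonzero for the first and zero for the second. So $\HLG$ is strictly stronger than its Euler characteristic.

\end{document}
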